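\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sumflat}{\sideset{}{^{\flat}}\sum}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Central zeros of Dedekind zeta functions]{The possible orders of vanishing of Dedekind zeta functions at the central point}
\author{Claude}
\date{Autonomous unpublished manuscript}

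\begin{abstract}
We determine which integers occur as the order of vanishing of a Dedekind zeta function at $s=1/2$: they are exactly the even non-negative integers. More precisely, we prove unconditionally that every number field $K$ has infinitely many quaternion extensions $L$ for which $\zeta_L/\zeta_K$ has a zero of order exactly two at $1/2$, and infinitely many for which it has no zero there.
\end{abstract}

\maketitle

\section{Introduction}

A conjecture going back to Chowla~\cite{Cho} predicts that no Dirichlet $L$-function vanishes at $s=1/2$. Serre has formulated the corresponding prediction for an irreducible Artin representation of $\mathrm{Gal}(\overline\Q/\Q)$. Its $L$-function should have a simple zero at $1/2$ if the representation is self-dual with root number $-1$, and no zero there otherwise (see Deninger~\cite{De}). This would determine
\[
\nu(K):=\ord_{s=1/2}\zeta_K(s)
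\]
for every number field $K$.

For Dirichlet characters the known results are statistical. Soundararajan~\cite{So} obtained the non-vanishing proportion $7/8$ in a family of real characters. Khan, Mili\'cevi\'c and Ngo~\cite{KMN} obtained $5/13$ for prime moduli, and Durkan and Pearce-Crump~\cite{DP} obtained $3/8$ for general moduli. Building on work of Bui, Pratt and Zaharescu~\cite{BPZ}, \v{C}ech and Matom\"aki~\cite{CM} reached $1-o(1)$ for suitable prime moduli, assuming that exceptional characters exist. According to the recent preprint~\cite{OA}, they do not.

Beyond the abelian case central zeros do occur. Armitage~\cite{Ar} found the first field with $\nu(K)>0$, and Fr\"ohlich~\cite{Fr} constructed infinitely many among the \emph{quaternion extensions} of $\Q$, that is, the Galois extensions whose group is the quaternion group $Q_8$ of order $8$. Omar~\cite{Om} studied their central zeros numerically. In the other direction, $\nu(K)=0$ for infinitely many quadratic fields by Jutila~\cite{Ju}, and for infinitely many non-Galois cubic fields by Shankar, S\"odergren and Templier~\cite{SST}.

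The functional equation shows that $\nu(K)$ is even, and composita of Fr\"ohlich's fields show that it is unbounded. However, root numbers give only lower bounds for $\nu(K)$. To obtain a prescribed value one must also exclude accidental zeros of every factor of $\zeta_K$, in fields of large degree. We show that parity is the only restriction.

\begin{cor}\label{cor:main}
Let $r\geq0$ and $k\geq\max(r,1)$ be integers. There are infinitely many totally real number fields $K$ of degree $8^k$ such that
\[
\ord_{s=1/2}\zeta_K(s)=2r.
\]
In particular, the values taken by $\nu$ are exactly $0,2,4,6,\dots$.
\end{cor}

\begin{remark}
We do not obtain an unconditional version of the theorem of \v{C}ech and Matom\"aki, and we do not improve the proportions quoted above. Our results concern exact orders of vanishing. They use no hypothesis on zeros and do not depend on~\cite{OA}.
\end{remark}

The corollary comes from a result over an arbitrary base field. The group $Q_8$ has three quadratic characters $\chi_1,\chi_2,\chi_3$ and one irreducible representation $\rho$ of dimension two. So a quaternion extension $L/K$ satisfies
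\begin{equation}\label{eq:factor}
\zeta_L(s)=\zeta_K(s)L(s,\chi_1)L(s,\chi_2)L(s,\chi_3)L(s,\rho)^2 .
\end{equation}
We prove that, for either root number of $\rho$, the four new $L$-functions can simultaneously have the least order allowed by their functional equations.

\begin{theorem}\label{thm:main}
Let $K$ be a number field and let $e\in\{0,1\}$. There are infinitely many quaternion extensions $L/K$, split at all real places of $K$, such that
\[
L(1/2,\chi_1)L(1/2,\chi_2)L(1/2,\chi_3)\neq0\qquad\text{and}\qquad \ord_{s=1/2}L(s,\rho)=e .
\]
For these extensions $\nu(L)=\nu(K)+2e$.
\end{theorem}

Since $\zeta(1/2)\neq0$, Corollary~\ref{cor:main} follows by starting from $\Q$ and applying the theorem $r$ times with $e=1$ and $k-r$ times with $e=0$. The later base fields in this tower are not explicit, so no numerical computation can replace the theorem.

We handle $L(s,\rho)$ with a theorem of Friedberg and Hoffstein~\cite{FH} on quadratic twists. Twisting does not change $\chi_1,\chi_2,\chi_3$, so we must first find a biquadratic extension of $K$ whose three $L$-values are non-zero and which embeds in a quaternion extension. Over $\Q$, Chinta~\cite{Chi} has computed a weighted mean value of biquadratic zeta functions at $1/2$. That average does not incorporate the embedding condition, which imposes a constraint at every ramified prime. The following proposition deals with both requirements.

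For $m\in K^\times$ let $\chi_m$ be the primitive Hecke character attached to $K(\sqrt m)/K$. We write $|\fa|$ for the norm of an ideal $\fa$.

\begin{prop}\label{prop:primes}
Let $K$ be a number field and let $a_0,b_0\in K^\times$. Let $S$ be a finite set of places, containing those above $2$ and $\infty$, outside which $a_0$ and $b_0$ are units. For every sufficiently large $Y$ there are $p,q\in\mathcal O_K$, generating prime ideals $\fp,\fq$ with $|\fp|\in[Y,2Y]$ and $|\fq|\in[Y^2,2Y^2]$, such that
\begin{enumerate}
\item[(i)] $p$ and $q$ are squares in $K_v$ for all $v\in S$;
\item[(ii)] $p$ is a square modulo $\fq$;
\item[(iii)] $L(1/2,\chi_{a_0p})L(1/2,\chi_{b_0q})L(1/2,\chi_{a_0b_0pq})\neq0$.
\end{enumerate}
\end{prop}

The proof, given in Section~\ref{sec:prop}, averages the product in (iii) over both primes. The third $L$-value is a bilinear form in $\chi_p$ and $\chi_q$. Heath-Brown's quadratic large sieve~\cite{HB}, extended to number fields by Goldmakher and Louvel~\cite{GL}, reduces this form to its first terms. What remains are twisted first moments over primes, of the kind studied by Jutila~\cite{Ju} over $\Q$. The different sizes of $\fp$ and $\fq$ allow the large sieve to detect condition (ii) as well.

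\section{The work of Witt, Waldspurger, Friedberg and Hoffstein}\label{sec:background}

Let $a,b\in K^\times$ be independent modulo squares. Witt~\cite{Wi} proved that $K(\sqrt a,\sqrt b)$ lies in a quaternion extension of $K$ if and only if the diagonal quadratic forms $\langle a,b,ab\rangle$ and $\langle1,1,1\rangle$ are isometric over $K$.

Over any field $F$ of characteristic zero, such an isometry exists if and only if there are $x,y\in F^3$ with
\begin{equation}\label{eq:vectors}
x\cdot x=a,\qquad y\cdot y=b,\qquad x\cdot y=0 ,
\end{equation}
the third basis vector being $x\times y$. Over a completion $K_v$ it exists if and only if
\[
\delta_v(a,b):=(a,b)_v(a,-1)_v(b,-1)_v=1,
\]
where $(\cdot,\cdot)_v$ is the Hilbert symbol. By the Hasse--Minkowski theorem, Witt's condition says that $\delta_v(a,b)=1$ for all $v$.

Next let $\pi$ be a cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_K)$ with trivial central character. Let $S'$ be a finite set of places containing the infinite places and those where $\pi$ ramifies. If $\chi$ is a Hecke character with $\chi^2=1$, then $\varepsilon(1/2,\pi_v\otimes\chi_v)=\chi_v(-1)$ for $v\notin S'$. As $\prod_v\chi_v(-1)=1$, the root number of $\pi\otimes\chi$ is
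\begin{equation}\label{eq:sign}
\varepsilon(1/2,\pi\otimes\chi)=\prod_{v\in S'}\chi_v(-1)\,\varepsilon(1/2,\pi_v\otimes\chi_v).
\end{equation}
This depends only on the components $\chi_v$ with $v\in S'$. By weak approximation, these can be prescribed to be any characters with $\chi_v^2=1$. We need two results.

\begin{enumerate}
\item[(W)] (Waldspurger~\cite{Wa}; see also~\cite{BM}.) If $\pi_v$ is supercuspidal, then $\chi_v(-1)\varepsilon(1/2,\pi_v\otimes\chi_v)$ takes both values $\pm1$ as $\chi_v$ runs over the characters with $\chi_v^2=1$.
\item[(FH)] (Friedberg and Hoffstein~\cite[Theorem B]{FH}.) Prescribe $\chi_v$ for $v\in S'$. If the sign~\eqref{eq:sign} is $1$, then $L(1/2,\pi\otimes\chi)\neq0$ for infinitely many quadratic $\chi$ with these components. If it is $-1$, then $L'(1/2,\pi\otimes\chi)\neq0$ for infinitely many such $\chi$.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:primes}}

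Fix a place $v_0$ of $K$ above $2$. We first find $\alpha,\beta\in K_{v_0}^\times$, independent modulo squares, with $\delta_{v_0}(\alpha,\beta)=1$. If $K_{v_0}=\Q_2$, take $\alpha=2$ and $\beta=3$. Otherwise $K_{v_0}^\times/K_{v_0}^{\times2}$ has dimension at least $4$ over $\mathbb F_2$, so the kernel $H$ of $(\cdot,-1)_{v_0}$ has dimension at least $3$. Take any $\alpha\neq1$ in $H$. The kernel of $(\alpha,\cdot)_{v_0}$ on $H$ has dimension at least $2$, and we take $\beta\notin\{1,\alpha\}$ in it.

Choose $x_0,y_0\in K_{v_0}^3$ satisfying~\eqref{eq:vectors} for $\alpha,\beta$. Approximate them closely by $x,y'\in K^3$, and put
\[
y=y'-\frac{x\cdot y'}{x\cdot x}\,x,\qquad a_0=x\cdot x,\qquad b_0=y\cdot y .
\]
Then $a_0/\alpha$ and $b_0/\beta$ are squares in $K_{v_0}$. Since $x\cdot y=0$, we have $\delta_v(a_0,b_0)=1$ for every $v$.

Apply Proposition~\ref{prop:primes} to $a_0,b_0$ and any admissible $S$, with $Y$ so large that $\fp\neq\fq$ lie outside $S$. Put $a=a_0p$ and $b=b_0q$. We claim that $\delta_v(a,b)=1$ for all $v$. For $v\in S$ this follows from (i), and for $v\notin S\cup\{\fp,\fq\}$ all entries are units. At $\fp$ we have
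\[
\delta_\fp(a,b)=(p,-b_0)_\fp\,(p,q)_\fp .
\]
The symbol $(p,-b_0)_v$ is trivial for $v\neq\fp$, by (i) if $v\in S$ and because its entries are units otherwise. The same holds for $(p,q)_v$, where at $v=\fq$ we use (ii). By Hilbert reciprocity both symbols are also trivial at $\fp$. In the same way $\delta_\fq(a,b)=(q,-a_0)_\fq(p,q)_\fq=1$.

By Witt's theorem, $K(\sqrt a,\sqrt b)$ lies in a quaternion extension of $K$. Let $\rho_0$ be its two-dimensional representation. It has trivial determinant and is induced from a character of $\mathrm{Gal}(\overline K/K(\sqrt a))$. Hence it corresponds to a cuspidal representation $\pi$ with trivial central character \cite[\S12]{JL}.

No proper subgroup of $Q_8$ maps onto $Q_8/\{\pm1\}$. Since $a$ and $b$ are independent modulo squares in $K_{v_0}$, the decomposition group at $v_0$ is therefore all of $Q_8$. So $\rho_0$ stays irreducible at $v_0$, and $\pi_{v_0}$ is supercuspidal.

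Take $S'$ as in Section~\ref{sec:background}; it contains $v_0$. At a real place $v$, complex conjugation acts in $\rho_0$ by $\pm1$, and we choose $\chi_v$ so that it acts trivially after twisting. At the other places of $S'\setminus\{v_0\}$ we take $\chi_v=1$. By (W) we can then choose $\chi_{v_0}$ so that the sign~\eqref{eq:sign} is $(-1)^e$. By (FH) and the functional equation, there is a quadratic character $\chi$ with these components such that
\[
\ord_{s=1/2}L(s,\rho_0\otimes\chi)=e .
\]

The image of $\rho=\rho_0\otimes\chi$ lies in $Q_8$ and maps onto $Q_8/\{\pm1\}$. So $\rho$ cuts out a quaternion extension $L/K$ that contains $K(\sqrt a,\sqrt b)$ and is split at the real places. Its quadratic characters are $\chi_a$, $\chi_b$ and $\chi_{ab}$, whose central values are non-zero by (iii). Now~\eqref{eq:factor} gives $\nu(L)=\nu(K)+2e$. As $L$ is ramified at $\fp$, letting $Y\to\infty$ gives infinitely many such fields. \qed

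\begin{remark}
If $\sqrt{-1}\notin K$, which is the only case needed for Corollary~\ref{cor:main}, one can avoid (W). Take instead a place $v_0$ of norm $3\bmod4$, let $\alpha$ be a uniformizer and let $\beta=-1$. Twisting by $\chi_{v_0}=(\alpha,\cdot)_{v_0}$ does not change $\rho_0$ at $v_0$, while $\chi_{v_0}(-1)=-1$. So this twist reverses the sign~\eqref{eq:sign}. Changing the root number of a quaternion field by a quadratic twist goes back to Fr\"ohlich~\cite{Fr}.
\end{remark}

\section{Proof of Proposition~\ref{prop:primes}}\label{sec:prop}

We may enlarge $S$ so that its finite places generate the narrow class group. In particular the ring $\mathcal O_S$ of $S$-integers is principal. Let $\fc$ be an ideal whose prime factors are the finite places of $S$, with exponents so large that any element congruent to $1$ modulo $\fc$ is a square at each of them. Let $I$ be the set of integral ideals coprime to $\fc$. A sum marked with $\flat$ runs over squarefree ideals in $I$.

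Below, $\varepsilon>0$ is arbitrarily small and $A>0$ is arbitrarily large, while $B$ denotes a constant depending only on $K$. Implied constants may depend on $\varepsilon$, $A$ and the fixed data.

Let $\mathcal P$ be the set of prime ideals having a totally positive generator congruent to $1$ modulo $\fc$. For $\fp,\fq\in\mathcal P$ we fix such generators $p,q$. They satisfy (i). The character $\chi_p$ has conductor $\fp$ and is trivial at every place of $S$.

For squarefree $\fn\in I$ fix a generator $m_\fn$ of $\fn\mathcal O_S$, and write $\chi_\fn=\chi_{m_\fn}$. Its conductor is $\fn$ times an ideal of bounded norm supported on $S$. Hilbert reciprocity for the pair $p,m_\fn$ gives
\begin{equation}\label{eq:recip}
\chi_p(\fn)=\chi_\fn(\fp)\qquad(\fp\in\mathcal P),
\end{equation}
both sides being zero if $\fp\mid\fn$.

Fix a smooth function $w\geq0$, supported in $[1,2]$ and not identically zero. Put
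\[
\E_{\fp\sim X}\,h(\fp):=\frac1X\sum_{\fp\in\mathcal P}h(\fp)\,w\Big(\frac{|\fp|}X\Big)\log|\fp| .
\]
The prime ideal theorem for ray classes gives $\E_{\fp\sim X}1\asymp1$ for large $X$. For $j\in\{0,1\}$ define
\[
\Sigma_j:=\E_{\fp\sim Y}\E_{\fq\sim Y^2}\,\chi_p(\fq)^j\,L(1/2,\chi_{a_0p})L(1/2,\chi_{b_0q})L(1/2,\chi_{a_0b_0pq}).
\]
We shall prove that
\begin{equation}\label{eq:goal}
\Sigma_0\gg(\log Y)^3\qquad\text{and}\qquad\Sigma_1\ll Y^{-1/5+\varepsilon}.
\end{equation}
Then $\Sigma_0+\Sigma_1\neq0$ for large $Y$. Only pairs satisfying (ii) and (iii) contribute to $\Sigma_0+\Sigma_1$, so the proposition follows.

\subsection{The large sieve}

For $M,N\geq1$ and complex $\alpha_\fn,\beta_\fm$ we have
\begin{align}
\sumflat_{|\fm|\leq M}\Big|\sumflat_{|\fn|\leq N}\alpha_\fn\chi_\fn(\fm)\Big|^2&\ll(MN)^\varepsilon(M+N)\sum|\alpha_\fn|^2,\label{eq:LS}\\
\sumflat_{|\fn|\leq N}\Big|\sumflat_{|\fm|\leq M}\beta_\fm\chi_\fn(\fm)\Big|^2&\ll(MN)^\varepsilon(M+N)\sum|\beta_\fm|^2.\label{eq:LSdual}
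\end{align}
Indeed, \eqref{eq:LS} is \cite[Theorem 1.1]{GL} for the characters of Fisher and Friedberg described in \cite[Section 2]{GL}. Each of our $\chi_\fn$ differs from the corresponding one of these by a character $\chi_\eta$, with $\eta$ in the finite group $\mathcal O_S^\times/\mathcal O_S^{\times2}$. It therefore suffices to split the sum over $\fn$ according to $\eta$. The bound~\eqref{eq:LSdual} follows by duality. We need two variants.

\begin{lemma}\label{lem:LS}
Let $\beta_\fm$ be supported on the ideals $\fm\in I$ with $|\fm|\leq M$, not necessarily squarefree. Then
\[
\sumflat_{|\fn|\leq N}\Big|\sum_\fm\beta_\fm\chi_\fn(\fm)\Big|^2\ll
\begin{cases}
(MN)^\varepsilon(M+N)M\max|\beta_\fm|^2&\text{in all cases},\\
M\sum|\beta_\fm|^2&\text{if }N^4\leq M.
\end{cases}
\]
\end{lemma}

\begin{proof}
For the first bound write $\fm=\fm_0\fd^2$ with $\fm_0$ squarefree. Apply Minkowski's inequality to the sum over $\fd$, and then~\eqref{eq:LSdual}. The term $\fd$ contributes
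\[
\ll(MN)^\varepsilon(M+N)^{1/2}M^{1/2}|\fd|^{-1}\max|\beta_\fm|
\]
to the square root of the left side, and we sum over $|\fd|\leq M^{1/2}$.

For the second bound consider $\sum_{\fm\in I}\chi_\fn(\fm)\chi_{\fn'}(\fm)e^{-|\fm|/M}$. This is $O(M)$ if $\fn=\fn'$. Otherwise the character is non-principal, with a modulus of norm $O(N^2)$. Mellin inversion and the convexity bound on $\re s=1/2$ then show that the sum is $O(M^{1/2}N)$. Hence
\[
\sum_{\fm\in I,\ |\fm|\leq M}\Big|\sumflat_{|\fn|\leq N}\alpha_\fn\chi_\fn(\fm)\Big|^2\ll(M+M^{1/2}N^2)\sum|\alpha_\fn|^2,
\]
and the claim follows by duality.
\end{proof}

\subsection{Character sums over primes}

For $0\leq\re u\leq1$ put
\[
T_X(\fk,u):=\E_{\fp\sim X}\,\chi_\fk(\fp)(|\fp|/X)^u .
\]

\begin{lemma}\label{lem:primes}
For $1\leq N\leq X^{3/5}$,
\[
\sumflat_{1<|\fk|\leq N}|T_X(\fk,u)|\ll(1+|u|)^B\big(N^{1/10}(\log X)^{-A}+N^{1/2}X^{-1/70}\big).
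\]
\end{lemma}

\begin{proof}
Let $w_u(x)=w(x)x^u$. In bounded vertical strips its Mellin transform is $O_j((1+|u|)^j(1+|s|)^{-j})$ for every $j\geq0$. All bounds below thus hold with a factor $(1+|u|)^B$, which we omit.

We detect $\fp\in\mathcal P$ with the narrow ray class characters $\xi$ modulo $\fc$, and fix one $\xi$. For $|\fk|>1$ the character $\theta=\xi\chi_\fk$ is non-principal, since it is ramified at the primes dividing $\fk$. If $N\leq(\log X)^{10(A+4)}$, the lemma follows by partial summation from the Siegel--Walfisz theorem over $K$ (see~\cite{Mi}). That theorem gives
\[
\sum_{|\fp|\leq x}\theta(\fp)\log|\fp|\ll_C x(\log x)^{-C}
\]
for every $C$ and every non-principal ray class character whose modulus has norm at most $(\log x)^C$.

Now suppose that $N$ is larger. Inserting the higher prime powers costs $O(NX^{-1/2+\varepsilon})$, which is acceptable. So it suffices to bound
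\begin{equation}\label{eq:Lambda}
\frac1X\sumflat_{1<|\fk|\leq N}\Big|\sum_{\fa\in I}\Lambda(\fa)\theta(\fa)w_u(|\fa|/X)\Big| .
\end{equation}
Let $Z=X^{1/30}$, and let the subscripts $\leq$ and $>$ denote restriction to norms at most $Z$ and greater than $Z$. On ideals of norm greater than $Z$, Vaughan's identity reads
\[
\Lambda=\mu_{\leq}*\log-\mu_\leq*\Lambda_\leq*1+\Lambda_>*(\mu_>*1).
\]

The first two terms give $O(Z^2)$ sums, with coefficients $O(\log X)$, of the form
\[
\sum_{\fm\in I}\theta(\fm)(\log|\fm|)^jw_u(|\fm|/M),\qquad j\in\{0,1\},\quad1\leq M\leq X.
\]
Each is $O(N^{1/2}X^\varepsilon)$, by Mellin inversion and the convexity bound on $\re s=0$. Their contribution to~\eqref{eq:Lambda} is
\[
\ll Z^2N^{3/2}X^{-1+\varepsilon}\ll N^{1/2}X^{-1/3+\varepsilon}.
\]

The third term splits into $O(\log X)$ bilinear sums over $|\fm_i|\in(M_i/2,M_i]$, where $M_1,M_2\geq Z$ and $M_1M_2\asymp X$. Their coefficients are bounded by $\log|\fm_1|$ and by the number of divisors of $\fm_2$. We separate the variables by Mellin inversion, and apply the Cauchy--Schwarz inequality in $\fk$ and Lemma~\ref{lem:LS}.

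If $N\leq X^{1/120}$, then $N^4\leq M_i$, and the second bound of that lemma gives a contribution
\[
\ll(\log X)^4\leq N^{1/10}(\log X)^{-A}.
\]
If $N>X^{1/120}$, the first bound gives
\[
\ll X^\varepsilon\max_{M_1,M_2}\Big(1+\frac N{M_1}\Big)^{1/2}\Big(1+\frac N{M_2}\Big)^{1/2}\ll X^\varepsilon\big(1+N^{1/2}X^{-1/60}\big),
\]
which is acceptable for small $\varepsilon$.
\end{proof}

\subsection{A twisted first moment}

Let $c\in\{a_0,b_0,a_0b_0\}$. Let $t$ be either one of our generators $p$, or a product $pq$ occurring in $\Sigma_j$, and write $|t|=|t\mathcal O_K|$. The character $\chi_{ct}=\chi_c\chi_t$ is non-trivial and has the same gamma factor $\gamma_c(s)$ as $\chi_c$. Its conductor is $t\,\mathfrak f_c$, where $\mathfrak f_c$ is the conductor of $\chi_c$. Its root number is $1$, because its $L$-function is a quotient of two Dedekind zeta functions. Hence
\[
L(1/2,\chi_{ct})=2\sum_\fa\frac{\chi_c(\fa)\chi_t(\fa)}{|\fa|^{1/2}}\cdot\frac1{2\pi i}\int_{(1)}G_c(u)\Big(\frac{|t|^{1/2}}{|\fa|}\Big)^u\frac{du}u,
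\]
where $G_c(u)=(|d_K|\,|\mathfrak f_c|)^{u/2}\gamma_c(1/2+u)/\gamma_c(1/2)$ and $d_K$ is the discriminant of $K$.

Write $\fa=\fs\fn\fd^2$, where $\fs\mid\fc^\infty$, $\fn,\fd\in I$ and $\fn$ is squarefree. Then $\chi_t(\fa)=\chi_t(\fn)$ unless $\fd$ has a prime factor in common with $t$. In that case $|\fa|\gg|t|^{2/3}$, and such terms are negligible. Summing over $\fs$ and $\fd$, we obtain
\begin{equation}\label{eq:AFE}
L(1/2,\chi_{ct})=\sumflat_\fn\frac{\chi_c(\fn)\chi_t(\fn)}{|\fn|^{1/2}}U_c\Big(\frac{|\fn|}{|t|^{1/2}}\Big)+O(|t|^{-A}),
\end{equation}
where
\begin{equation}\label{eq:U}
U_c(x)=\frac1{2\pi i}\int_{(\sigma)}F_c(u)x^{-u}\,du\qquad(\sigma>0)
\end{equation}
and
\[
F_c(u)=\frac{2G_c(u)}u\prod_{\fl\mid\fc}\Big(1-\frac{\chi_c(\fl)}{|\fl|^{1/2+u}}\Big)^{-1}\sum_{\fd\in I}\frac1{|\fd|^{1+2u}} .
\]

The function $F_c$ continues to $\re u>-1/2$ and decays rapidly on vertical lines. Its only pole there is a double pole at $0$, with a positive leading coefficient $\kappa_c$. Thus the real function $U_c$ satisfies
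\begin{equation}\label{eq:Ubounds}
U_c(x)=\kappa_c\log(1/x)+O(1)\quad(x\leq1),\qquad U_c(x)\ll x^{-A}\quad(x\geq1).
\end{equation}
Moreover, for $0<\sigma\leq1$ and any fixed $j$,
\begin{equation}\label{eq:Fint}
\int_{(\sigma)}|F_c(u)|(1+|u|)^j\,|du|\ll\sigma^{-1}.
\end{equation}

When $t=p$ and $|\fp|\asymp X$, we may truncate~\eqref{eq:AFE} at $|\fn|\leq X^{11/20}$. Using~\eqref{eq:recip}, \eqref{eq:U} with $\sigma=1/\log X$, and~\eqref{eq:LS}, we get
\begin{equation}\label{eq:second}
\E_{\fp\sim X}|L(1/2,\chi_{cp})|^2\ll X^\varepsilon .
\end{equation}

For $0\leq\re u\leq1/2$ define the twisted first moment and its diagonal part by
\begin{align*}
\mathcal M_{c,X}(\fn,u)&:=\E_{\fp\sim X}\,L(1/2,\chi_{cp})\chi_\fn(\fp)(|\fp|/X)^u,\\
\mathcal D_{c,X}(\fn,u)&:=\frac{\chi_c(\fn)}{|\fn|^{1/2}}\,\E_{\fp\sim X}\,U_c\Big(\frac{|\fn|}{|\fp|^{1/2}}\Big)(|\fp|/X)^u .
\end{align*}
By~\eqref{eq:LSdual} and~\eqref{eq:second}, for all $N\geq1$,
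\begin{equation}\label{eq:Mlarge}
\sumflat_{|\fn|\leq N}|\mathcal M_{c,X}(\fn,u)|^2\ll(NX)^\varepsilon\Big(1+\frac NX\Big).
\end{equation}
For small $N$ we can be more precise.

\begin{lemma}\label{lem:first}
For $1\leq N\leq X^{1/100}$,
\[
\Big(\sumflat_{|\fn|\leq N}|\mathcal M_{c,X}(\fn,u)-\mathcal D_{c,X}(\fn,u)|^2\Big)^{1/2}\ll(1+|u|)^BN^{1/5}(\log X)^{-A}.
\]
\end{lemma}

\begin{proof}
For squarefree ideals write $\fm\circ\fn=\fm\fn/(\fm,\fn)^2$. This is a group law in which every element is its own inverse. If $\fp\nmid\fm\fn$, then~\eqref{eq:recip} gives $\chi_p(\fm)\chi_\fn(\fp)=\chi_{\fm\circ\fn}(\fp)$.

Insert the truncated form of~\eqref{eq:AFE}, with summation variable $\fm$, into $\mathcal M_{c,X}$. The term $\fm=\fn$ gives $\mathcal D_{c,X}$. Up to a negligible error, the difference is therefore
\[
\frac1{2\pi i}\int_{(1/\log X)}F_c(z)X^{z/2}\sumflat_{\substack{|\fm|\leq X^{11/20}\\ \fm\neq\fn}}\frac{\chi_c(\fm)}{|\fm|^{1/2+z}}\,T_X(\fm\circ\fn,u+z/2)\,dz .
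\]
Put $\fk=\fm\circ\fn$, so that $1<|\fk|\leq X^{3/5}$. For fixed $\fk$, the ideals $\fk\circ\fn$ with $|\fn|\leq N$ are distinct and have norms between $|\fk|/N$ and $X$. Hence
\[
\sumflat_{|\fn|\leq N}\frac1{|\fk\circ\fn|}\ll\min\Big(\log X,\frac{N^2}{|\fk|}\Big).
\]
By Minkowski's inequality, the $\ell^2$-norm in $\fn$ of the integral is
\[
\ll(\log X)^{1/2}\int_{(1/\log X)}|F_c(z)|\sumflat_{1<|\fk|\leq X^{3/5}}\min\Big(1,\frac N{|\fk|^{1/2}}\Big)|T_X(\fk,u+z/2)|\,|dz| .
\]
We split $|\fk|$ into dyadic ranges and use Lemma~\ref{lem:primes} and~\eqref{eq:Fint}. This gives the bound
\[
\ll(1+|u|)^B(\log X)^3\big(N^{1/5}(\log X)^{-A}+NX^{-1/70}\big).
\]
Since $N\leq X^{1/100}$ and $A$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of~\eqref{eq:goal}}

In both $\Sigma_0$ and $\Sigma_1$ we apply~\eqref{eq:AFE} to the third $L$-value, truncated at $|\fn|\leq Y^{8/5}$, and use~\eqref{eq:U} with $\sigma=1/\log Y$.

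We begin with $\Sigma_0$. Abbreviate
\[
\mathcal M_1=\mathcal M_{a_0,Y}(\fn,u/2),\qquad\mathcal M_2=\mathcal M_{b_0,Y^2}(\fn,u/2),
\]
and define $\mathcal D_1,\mathcal D_2$ similarly. As $\chi_{pq}(\fn)=\chi_\fn(\fp)\chi_\fn(\fq)$, the two averages separate:
\begin{equation}\label{eq:Sigma0}
\Sigma_0=\frac1{2\pi i}\int_{(\sigma)}F_{a_0b_0}(u)Y^{3u/2}\sumflat_{|\fn|\leq Y^{8/5}}\frac{\chi_{a_0b_0}(\fn)}{|\fn|^{1/2+u}}\mathcal M_1\mathcal M_2\,du+O(Y^{-1}).
\end{equation}

By the Cauchy--Schwarz inequality and~\eqref{eq:Mlarge}, a dyadic range $|\fn|\asymp N$ with $Y^{1/100}\leq N\leq Y^{8/5}$ contributes
\[
\ll Y^\varepsilon N^{-1/2}\Big(1+\frac NY\Big)^{1/2}\ll Y^{-1/200+\varepsilon}.
\]
In the range $|\fn|\leq Y^{1/100}$, the $\ell^2$-norms of $\mathcal D_1$ and $\mathcal D_2$ are $O((\log Y)^{3/2})$ by~\eqref{eq:Ubounds}. So by Lemma~\ref{lem:first} and~\eqref{eq:Fint}, replacing $\mathcal M_1\mathcal M_2$ by $\mathcal D_1\mathcal D_2$ for $|\fn|\asymp N$ costs
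\[
\ll N^{-1/2+2/5}(\log Y)^{-A},
\]
and this is summable over dyadic $N$.

Now $\chi_{a_0}(\fn)\chi_{b_0}(\fn)\chi_{a_0b_0}(\fn)=1$ for $\fn\in I$. Evaluating the integral in~\eqref{eq:Sigma0} by~\eqref{eq:U}, we find that, up to an error $o(1)$, the sum $\Sigma_0$ equals
\[
\sumflat_{|\fn|\leq Y^{1/100}}\frac1{|\fn|^{3/2}}\,\E_{\fp\sim Y}\E_{\fq\sim Y^2}\,U_{a_0}\Big(\frac{|\fn|}{|\fp|^{1/2}}\Big)U_{b_0}\Big(\frac{|\fn|}{|\fq|^{1/2}}\Big)U_{a_0b_0}\Big(\frac{|\fn|}{|\fp\fq|^{1/2}}\Big).
\]
By~\eqref{eq:Ubounds} each of the three weights is positive and $\gg\log Y$. Hence $\Sigma_0\gg(\log Y)^3$.

In $\Sigma_1$ only ideals $\fn$ with $\fp\nmid\fn$ contribute. For these~\eqref{eq:recip} gives
\[
\chi_p(\fq)\chi_q(\fn)=\chi_q(\fp\fn)=\chi_{\fp\fn}(\fq),
\]
where we have also used $\chi_p(\fq)=\chi_q(\fp)$, which is Hilbert reciprocity for the pair $p,q$. Therefore
\[
\Sigma_1=\frac1{2\pi i}\int_{(\sigma)}F_{a_0b_0}(u)\,\E_{\fq\sim Y^2}\,L(1/2,\chi_{b_0q})|\fq|^{u/2}\sumflat_{|\fk|\leq2Y^{13/5}}\alpha_\fk\chi_\fk(\fq)\,du+O(Y^{-1}),
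\]
where
\[
\alpha_\fk=\frac1Y\sum_{\substack{\fp\fn=\fk\\ \fp\in\mathcal P,\ |\fn|\leq Y^{8/5}}}w\Big(\frac{|\fp|}Y\Big)(\log|\fp|)\,|\fp|^{u/2}L(1/2,\chi_{a_0p})\frac{\chi_{a_0b_0}(\fn)\chi_p(\fn)}{|\fn|^{1/2+u}} .
\]
Each $\fk$ has at most two prime factors of norm at least $Y$. So~\eqref{eq:second} gives $\sum|\alpha_\fk|^2\ll Y^{-1+\varepsilon}$, and~\eqref{eq:LS} yields
\[
\E_{\fq\sim Y^2}\Big|\sumflat_{|\fk|\leq2Y^{13/5}}\alpha_\fk\chi_\fk(\fq)\Big|^2\ll Y^{-2+\varepsilon}\cdot Y^{13/5}\cdot Y^{-1}=Y^{-2/5+\varepsilon}.
\]
The Cauchy--Schwarz inequality, \eqref{eq:second} and~\eqref{eq:Fint} now give $\Sigma_1\ll Y^{-1/5+\varepsilon}$. This proves~\eqref{eq:goal}, and with it Proposition~\ref{prop:primes}. \qed

\begin{thebibliography}{99}

\bibitem{Ar} J.~V. Armitage. Zeta functions with a zero at $s=\frac12$. \emph{Invent. Math.}, 15:199--205, 1972.

\bibitem{BM} E.~M. Baruch and Z.~Mao. Central value of automorphic $L$-functions. \emph{Geom. Funct. Anal.}, 17:333--384, 2007.

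\bibitem{BPZ} H.~M. Bui, K.~Pratt, and A.~Zaharescu. Exceptional characters and nonvanishing of Dirichlet $L$-functions. \emph{Math. Ann.}, 380:593--642, 2021.

\bibitem{CM} M.~\v{C}ech and K.~Matom\"aki. A note on exceptional characters and non-vanishing of Dirichlet $L$-functions. arXiv preprint, 2023.

\bibitem{Chi} G.~Chinta. Mean values of biquadratic zeta functions. \emph{Invent. Math.}, 160:145--163, 2005.

\bibitem{Cho} S.~Chowla. \emph{The Riemann hypothesis and Hilbert's tenth problem}. Gordon and Breach, New York, 1965.

\bibitem{De} C.~Deninger. Is there a Birch and Swinnerton-Dyer conjecture for Dedekind zeta functions? arXiv:2504.15767, 2025.

\bibitem{DP} B.~Durkan and A.~Pearce-Crump. Central non-vanishing of Dirichlet $L$-functions. arXiv:2609.06167, 2026.

\bibitem{FH} S.~Friedberg and J.~Hoffstein. Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$. \emph{Ann. of Math. (2)}, 142:385--423, 1995.

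\bibitem{Fr} A.~Fr\"ohlich. Artin root numbers and normal integral bases for quaternion fields. \emph{Invent. Math.}, 17:143--166, 1972.

\bibitem{GL} L.~Goldmakher and B.~Louvel. A quadratic large sieve inequality over number fields. \emph{Math. Proc. Cambridge Philos. Soc.}, 154:193--212, 2013.

\bibitem{HB} D.~R. Heath-Brown. A mean value estimate for real character sums. \emph{Acta Arith.}, 72:235--275, 1995.

\bibitem{JL} H.~Jacquet and R.~P. Langlands. \emph{Automorphic forms on $\mathrm{GL}(2)$}. Lecture Notes in Mathematics 114, Springer, Berlin, 1970.

\bibitem{Ju} M.~Jutila. On the mean value of $L(\frac12,\chi)$ for real characters. \emph{Analysis}, 1:149--161, 1981.

\bibitem{KMN} R.~Khan, D.~Mili\'cevi\'c, and H.~T. Ngo. Nonvanishing of Dirichlet $L$-functions, II. \emph{Math. Z.}, 300:1603--1613, 2022.

\bibitem{Mi} T.~Mitsui. Generalized prime number theorem. \emph{Jpn. J. Math.}, 26:1--42, 1956.

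\bibitem{Om} S.~Omar. On Artin $L$-functions for octic quaternion fields. \emph{Experiment. Math.}, 10:237--245, 2001.

\bibitem{OA} OpenAI. The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{SST} A.~Shankar, A.~S\"odergren, and N.~Templier. Central values of zeta functions of non-Galois cubic fields. arXiv:2107.10900, 2021.

\bibitem{So} K.~Soundararajan. Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$. \emph{Ann. of Math. (2)}, 152:447--488, 2000.

\bibitem{Wa} J.-L. Waldspurger. Correspondances de Shimura et quaternions. \emph{Forum Math.}, 3:219--307, 1991.

\bibitem{Wi} E.~Witt. Konstruktion von galoisschen K\"orpern der Charakteristik $p$ zu vorgegebener Gruppe der Ordnung $p^f$. \emph{J. Reine Angew. Math.}, 174:237--245, 1936.

\end{thebibliography}

\end{document}
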